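\documentclass{amsart}
\usepackage{amsthm, amssymb, amsfonts}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ol}{\overline}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[A logarithmic exponent for counting algebraic tori]{A logarithmic exponent for counting algebraic tori over $\bQ$ by Artin conductor}
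\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there are $O_n(X^{3\log_3 n+C})$ algebraic tori over $\bQ$ of dimension $n$ and Artin conductor at most $X$, where $C$ is an absolute constant. This improves the exponent $\exp(C(\log n)^2)$ obtained by Lee. If the Galois group has no large alternating composition factor, the exponent is bounded independently of the dimension. We also show that the growth exponent for $n$-dimensional tori exceeds the one for number fields of degree at most $2n$ by no more than an absolute constant.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Counting number fields and algebraic tori}

Fix an algebraic closure $\ol{\bQ}$ of $\bQ$, with ring of integers $\ol{\bZ}$ and Galois group $G_{\bQ}$. Homomorphisms from $G_{\bQ}$ are always continuous. Subscripts on $\ll$ and $O$ list the parameters on which the implied constant may depend. We write $D_K$ for the absolute discriminant of a number field $K$, and $N_n(X)$ for the number of fields of degree $n$ with $D_K\le X$, up to isomorphism.

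It is expected that $N_n(X)$ grows linearly in $X$ for each $n\ge2$. Following work of Schmidt \cite{Sch95}, Ellenberg--Venkatesh \cite{EV06} and Couveignes \cite{Cou20}, Lemke Oliver--Thorne \cite{LOT22} proved that $N_n(X)\ll_n X^{c(\log n)^2}$. The assertion that $N_n(X)\ll_n X^C$ for an absolute constant $C$ is open, and Lemke Oliver \cite{LO23} calls it the \emph{uniform exponent conjecture}. He proved it for Galois groups whose alternating composition factors have bounded degree and whose classical composition factors have bounded rank \cite[Corollary 1.7]{LO23}.

An $n$-dimensional torus $T$ over $\bQ$ is determined by the action of $G_{\bQ}$ on its character lattice $X^*(T)\cong\bZ^n$. The image of this action is a finite group $G_T\le\GL_n(\bZ)$, and the conductor $C(T)$ is the Artin conductor of $X^*(T)\otimes\bQ$. For example, $C(R_{K/\bQ}\G_m)=D_K$. Let $N_n^{\tor}(X)$ count the $n$-dimensional tori with $C(T)\le X$ up to isomorphism, and let $N_n^{\tor}(X;H)$ count those for which $G_T$ is conjugate to $H$. Then
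\begin{equation}\label{eq:sum}
N_n^{\tor}(X)=\sum_H N_n^{\tor}(X;H),
\end{equation}
the sum being over the finitely many conjugacy classes of finite subgroups of $\GL_n(\bZ)$.

Lee \cite[Conjecture 3.1]{Lee26a} conjectured that $N_n^{\tor}(X)\sim c_nX(\log X)^{n-1}$, and obtained the upper bound $X^{1+o(1)}$ for $n=2,3$ \cite{Lee23, Lee26a}. In arbitrary dimension $n\ge2$, he recently proved \cite[Theorem 1.1]{Lee26b} that
\begin{equation}\label{eq:lee}
N_n^{\tor}(X)\ll_n X^{\exp(C(\log n)^2)}.
\end{equation}
This exponent is far larger than the one known for number fields. Our purpose is to lower it to $O(\log n)$, and to show that passing from fields to tori costs only a bounded amount in the exponent.

\subsection{Main results}

Our main result is the following improvement of \eqref{eq:lee}.

\begin{theorem}\label{thm:main}
For an absolute constant $C$ and all $n\ge1$, we have
$$
N_n^{\tor}(X)\ll_n X^{3\log_3n+C}.
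$$
\end{theorem}

The logarithm is caused by large alternating groups alone.

\begin{theorem}\label{thm:alt}
Let $a\ge4$ be an integer, and let $H\le\GL_n(\bZ)$ be a finite group with no composition factor $A_m$ with $m>a$. Then
$$
N_n^{\tor}(X;H)\ll_H X^{3\log_3a+C},
$$
where $C$ is absolute. In particular, one exponent works for all solvable $H$ in all dimensions.
\end{theorem}

No restriction is placed on the composition factors of Lie type. Both theorems come from a comparison with number fields. Define
$$
\tau_n:=\limsup_{X\to\infty}\frac{\log N_n^{\tor}(X)}{\log X}
\quad\text{and}\quad
\alpha_n:=\max_{k\le n}\ \limsup_{X\to\infty}\frac{\log N_k(X)}{\log X}.
$$

\begin{theorem}\label{thm:comp}
For an absolute constant $C$ and all $n\ge1$, we have $\alpha_n\le\tau_n\le\alpha_{2n}+C$.
\end{theorem}

Lee's conjecture predicts that $\tau_n=1$. We do not prove this, nor that $\tau_n$ is bounded. By Theorem \ref{thm:comp}, the boundedness of $\tau_n$ is equivalent to the uniform exponent conjecture for number fields, and any improvement of the bounds for fields carries over to tori. The bound of \cite{LOT22} is not strong enough to give Theorem \ref{thm:main} in this way, so we prove the estimate for fields that we need (Corollary \ref{cor:fields}).

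Lee's proof of \eqref{eq:lee} rests on finding a short orbit in an irreducible representation \cite[Theorem 1.2]{Lee26b}. We use instead an orbit in which few points are moved; its length plays no role. For a representation $V$ of a finite group $G$ and $g\in G$, put $\rk_V(g):=\dim V-\dim V^g$.

\begin{theorem}\label{thm:orbit}
There is an absolute constant $\kappa$ with the following property. Every irreducible rational representation $V$ of a finite group $G$ contains a vector $v\ne0$ such that
$$
\frac{\#\{x\in G\cdot v:gx\ne x\}}{|G\cdot v|}\le\kappa\,\frac{\rk_V(g)}{\dim V}\quad\text{for all }g\in G.
$$
\end{theorem}

As in \cite{Lee26b}, we work with the tuning submodules of Wood--Yasuda \cite{WY15} and Dummit \cite{Dum14}. Theorem \ref{thm:orbit} bounds all of their successive minima. As in \cite{EV06, Cou20, LOT22}, we then evaluate invariant polynomials on tuples of small vectors. Rather than count the values of the invariants, we show that few of these tuples can be congruent modulo a suitable prime. This step uses the determinant method of Bombieri--Pila \cite{BP89}, in the $p$-adic form of Heath-Brown \cite{HB02} and Salberger \cite{Sal07}. It requires invariants of low degree with prescribed jets, in the spirit of the link between Seshadri constants and approximation found by McKinnon--Roth \cite{MR15}. We construct them from a regular orbit on the reduction of the lattice modulo $3$. A different relation between base sizes and invariants appears in \cite{LO23}, as does the comparison of discriminants through inertia elements, which goes back to \cite{EV06, Bha25}. Section \ref{sec:general} depends on the classification of finite simple groups.

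\section{Preliminaries}

Let $G$ be a finite group and $V$ a rational $G$-representation. For $\varphi:G_{\bQ}\to G$, let $L_\varphi$ be the fixed field of $\ker\varphi$ and let $C_V(\varphi)$ be the Artin conductor of $\varphi^*V$. When $V$ is faithful, put
$$
N(X;G,V):=\#\{\varphi:G_{\bQ}\twoheadrightarrow G:C_V(\varphi)\le X\},\qquad
\beta(G,V):=\inf\{b\ge0:N(X;G,V)\ll_{G,V,b}X^b\}.
$$
A choice of basis of the character lattice gives \cite[Lemma 2.1]{Lee26b}
\begin{equation}\label{eq:tori}
N_n^{\tor}(X;H)\le N(X;H,\bQ^n).
\end{equation}

For a $G$-set $\Omega$, we abbreviate $\rk_{\bQ[\Omega]}$ and $C_{\bQ[\Omega]}$ to $\rk_\Omega$ and $C_\Omega$. Thus $\rk_\Omega(g)$ is $|\Omega|$ minus the number of cycles of $g$. If $\varphi$ is surjective and $\Omega=G/J$, then $C_\Omega(\varphi)=D_K$ for $K=L_\varphi^J$. For a transitive group $P\le S_k$, put $\alpha(P):=\beta(P,\bQ^k)$. Each field arises from $O_k(1)$ surjections onto $P$, so $\alpha(P)\le\alpha_k$.

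\begin{lemma}\label{lem:cond}
Let $U$ and $V$ be rational $G$-representations, and let $t>0$. If $\rk_U(g)\le t\rk_V(g)$ for all $g\in G$, then $C_U(\varphi)\ll_{G,U}C_V(\varphi)^t$ for all $\varphi:G_{\bQ}\to G$.
\end{lemma}

\begin{proof}
At a prime $p\nmid|G|$, the image of inertia is generated by one element $g$, and the two conductor exponents are $\rk_U(g)$ and $\rk_V(g)$. At a prime $p$ dividing $|G|$, the exponent for $U$ is bounded because the set of homomorphisms $G_{\bQ_p}\to G$ is finite.
\end{proof}

\subsection{Tuning submodules and small bases}

Let $M$ be a $G$-lattice of rank $m$, with a fixed basis. On $\ol{\bZ}\otimes M=\ol{\bZ}^m$, the group $G_{\bQ}$ acts through the first factor and $G$ acts through the second. The \emph{tuning submodule} of $\varphi$ is
$$
\Xi_M(\varphi):=\{x\in\ol{\bZ}\otimes M:\sigma(x)=\varphi(\sigma)^{-1}x\text{ for all }\sigma\in G_{\bQ}\}.
$$
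Its elements have coordinates in $L_\varphi$, and it spans $\ol{\bQ}\otimes M$ by Galois descent. Let $\|x\|$ be the largest absolute value of a conjugate of a coordinate of $x$. Let $\lambda_M(\varphi)$ be the least $B$ such that the vectors $x\in\Xi_M(\varphi)$ with $\|x\|\le B$ span $\ol{\bQ}\otimes M$. Note that $\lambda_{M^{\oplus r}}(\varphi)=\lambda_M(\varphi)$.

\begin{lemma}\label{lem:minima}
Suppose that the orbit $\Omega=G\cdot v$ of $v\in M$ spans $M\otimes\bQ$. Then every surjection $\varphi:G_{\bQ}\twoheadrightarrow G$ satisfies $\lambda_M(\varphi)\ll_{G,M,v}C_\Omega(\varphi)^{1/|\Omega|}$.
\end{lemma}

\begin{proof}
Identify $G$ with $\Gal(L_\varphi/\bQ)$. Let $J$ be the stabilizer of $v$, and put $K=L_\varphi^J$ and $k=|\Omega|$. By \cite[Theorem 3.1]{BST20}, there are linearly independent $a_1,\ldots,a_k\in\cO_K$ all of whose conjugates are $O_k(D_K^{1/k})$. The vectors
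$$
x_i:=\sum_{gJ\in G/J}g(a_i)\otimes gv
$$
lie in $\Xi_M(\varphi)$ and satisfy $\|x_i\|\ll_{G,M,v}D_K^{1/k}$. The matrix $(g(a_i))_{gJ,i}$ is invertible, so their $\ol{\bQ}$-span contains $\Omega$.
\end{proof}

\subsection{Jets of invariant polynomials}

An orbit is called \emph{regular} if its stabilizers are trivial. Write $\bZ[Y]=\bZ[Y_1,\ldots,Y_m]$ for the ring of polynomial functions on $M$. For a field $\bF$ and $y\in\bF^m$, let $\fm_y\subset\bF[Y]$ be the ideal of $y$.

\begin{lemma}\label{lem:jets}
Suppose that $G_0\le G$ has a regular orbit on $M/3M$. For $i\ge0$, let $R_i$ be the group of $G_0$-invariant polynomials in $\bZ[Y]$ of degree at most $3i+2m$. There is a nonzero $J_i\in\bZ[Y]$ such that $R_i$ spans $\bF[Y]/\fm_y^{i+1}$ for every field $\bF$ and every $y\in\bF^m$ with $J_i(y)\ne0$.
\end{lemma}

\begin{proof}
Let $u\in\bF_3^m$ have trivial stabilizer in $G_0$. The polynomials $P_\nu:=Y_\nu^3-Y_\nu$ generate the ideal $I=\prod_{y\in\bF_3^m}\fm_y$ of $\bF_3[Y]$. By repeated division, $\bF_3[Y]$ is spanned by the products $\prod_\nu P_\nu^{a_\nu}Y_\nu^{b_\nu}$ with $b_\nu\le2$. Those with $\sum a_\nu>i$ lie in $I^{i+1}$. Hence the polynomials of degree at most $3i+2m$ map onto
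$$
\bF_3[Y]/I^{i+1}\cong\prod_{y\in\bF_3^m}\bF_3[Y]/\fm_y^{i+1}.
$$
Given a class modulo $\fm_u^{i+1}$, we may therefore choose $f\in\bZ[Y]$ of degree at most $3i+2m$ whose reduction represents this class and lies in $\fm_y^{i+1}$ for all $y\ne u$. Since $gu\ne u$ for $1\ne g\in G_0$, the invariant $\sum_{g\in G_0}f\circ g\in R_i$ represents the same class. Thus $R_i$ spans $\bF_3[Y]/\fm_u^{i+1}$.

Now let $f$ run over a $\bZ$-basis of $R_i$, and form the matrix of coefficients in $f(Y+Z)$ of the monomials in $Z$ of degree at most $i$. Its entries lie in $\bZ[Y]$, and it has rank $\binom{m+i}{m}$ at $y$ exactly when $R_i$ spans $\bF[Y]/\fm_y^{i+1}$. Take for $J_i$ a minor of this size which does not vanish at $u$.
\end{proof}

The next proposition is our only counting device. It is important that the bound is uniform in $\psi$.

\begin{proposition}\label{prop:lifts}
Let $M$ be a faithful $G$-lattice of rank $m$, and let $G_0$ be a normal subgroup of $G$ with a regular orbit on $M/3M$. For all $\psi:G_{\bQ}\to G/G_0$, $B\ge1$ and $\varepsilon>0$,
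$$
\#\{\varphi:G_{\bQ}\to G:\varphi\text{ lifts }\psi,\ \lambda_M(\varphi)\le B\}\ll_{G,M,\varepsilon}B^{(3+\varepsilon)m}.
$$
\end{proposition}

\begin{proof}
All constants in this proof depend only on $G$, $M$ and $\varepsilon$, and we may assume that $B$ is large. Put $s:=\lceil8m/\varepsilon\rceil$ and $h:=2\binom{m+s}{m}$. Let $J\in\bZ[Y]$ be the product of $J_0,\ldots,J_{h-1}$ and, for each $1\ne g\in G$, one nonzero coordinate of $gY-Y$.

We first attach a label to each $\varphi$ being counted. Choose a basis $\xi_1,\ldots,\xi_m\in\Xi_M(\varphi)$ of $\ol{\bQ}\otimes M$ with $\|\xi_\nu\|\le B$. The polynomial $J(\sum t_\nu\xi_\nu)$ in $t_1,\ldots,t_m$ is nonzero, so it does not vanish on all of $\{0,\ldots,\deg J\}^m$. This gives $x_\varphi\in\Xi_M(\varphi)$ with $J(x_\varphi)\ne0$ and $\|x_\varphi\|\ll B$. The stabilizer of $x_\varphi$ in $G$ is trivial, so $x_\varphi$ determines $\varphi$.

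The norm of $J(x_\varphi)$ from $L_\varphi$ to $\bQ$ is a nonzero integer of absolute value less than $B^b$, for a constant integer $b$. By Bertrand's postulate, we may fix $b$ primes in the interval $(B^{3+\varepsilon},2^bB^{3+\varepsilon}]$. Fix also a prime of $\ol{\bZ}$ above each of them. For every $\varphi$, one of these primes $\fl\mid\ell$ does not contain $J(x_\varphi)$. Choose one, and label $\varphi$ by the pair $(\fl,y)$, where $y:=x_\varphi\bmod\fl\in\ol{\bF}_\ell^m$.

If $\sigma$ is in the inertia group of $\fl$, then $\varphi(\sigma)$ fixes $y$, and so $\varphi(\sigma)=1$ because $J(y)\ne0$. Thus $L_\varphi$ is unramified at $\ell$. Applying a Frobenius element shows that $(y_1^\ell,\ldots,y_m^\ell)=gy$ for some $g\in G$. For each $g$ this system has at most $\ell^m$ solutions, since its coordinate ring is spanned by the monomials with all exponents less than $\ell$. There are therefore $O(B^{(3+\varepsilon)m})$ labels. It remains to show that each is used fewer than $h$ times.

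Suppose that distinct $\varphi_1,\ldots,\varphi_h$ have the label $(\fl,y)$, and let $x_1,\ldots,x_h$ be their vectors, which are distinct. Let $L$ be the compositum of the fields $L_{\varphi_j}$, and let $\cO$ be the localization of $\cO_L$ at $\fl\cap\cO_L$. It has uniformizer $\ell$; call its residue field $\bF$. The image $A$ of the evaluation map
$$
\cO[Y]\to\cO^h,\qquad f\mapsto(f(x_1),\ldots,f(x_h)),
$$
is free of rank $h$, so $\ol A:=A/\ell A$ has dimension $h$ over $\bF$. Let $\fn\subset\ol A$ be the image of $\fm_y$. It is generated by the elements $z_\nu:=Y_\nu-x_{1,\nu}$. The relation $\prod_j(Y_\nu-x_{j,\nu})=0$ in $A$ gives $z_\nu^h=0$ in $\ol A$. Hence $\fn$ is nilpotent, and $\fn^h=0$. Put
$$
e_i:=\dim_{\bF}\fn^i/\fn^{i+1}\quad\text{and}\quad w:=\sum_{i=0}^{h-1}ie_i.
$$
Since $\sum_ie_i=h$ and $\sum_{i<s}e_i\le\binom{m+s}{m}=h/2$, we have $w\ge sh/2$. By Nakayama's lemma, $A$ has a basis consisting, for each $i$, of $e_i$ monomials of degree $i$ in the $z_\nu$. Such a monomial lies in $\ell^i\cO^h$. Therefore
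\begin{equation}\label{eq:div}
\text{the determinant of any $h$ vectors of $A\subset\cO^h$ lies in $\ell^w\cO$.}
\end{equation}

For $i<h$, Lemma \ref{lem:jets} shows that $R_i$ spans $\ol A/\fn^{i+1}$, so its span in $\ol A$ has dimension at least $e_0+\cdots+e_i$. For $i=0,1,\ldots$ in turn, we can thus select $e_i$ members of a fixed $\bZ$-basis of $R_i$ so that all the selected polynomials $f_1,\ldots,f_h$ are independent in $\ol A$. They form a basis of $A$, and hence
$$
\Delta:=\det(f_k(x_j))_{k,j}\ne0,\qquad\sum_k\deg f_k\le3w+2mh\le(3+\varepsilon/2)w.
$$
Let $\sigma\in G_{\bQ}$ and $g=\varphi_1(\sigma)$. Every $\varphi_j(\sigma)$ lies in $gG_0$ and the $f_k$ are $G_0$-invariant, so
$$
\sigma(\Delta)=\det\bigl((f_k\circ g^{-1})(x_j)\bigr)_{k,j}.
$$
By \eqref{eq:div}, every conjugate of $\Delta$ lies in $\ell^w\cO$. The norm of $\Delta$ from $L$ to $\bQ$ is thus a nonzero integer divisible by $\ell^{w[L:\bQ]}$. On the other hand, the $f_k$ belong to a fixed finite set, so every conjugate of $\Delta$ is $O(B^{(3+\varepsilon/2)w})$. It follows that $\ell\ll B^{3+\varepsilon/2}$. For large $B$, this contradicts $\ell>B^{3+\varepsilon}$.
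\end{proof}

\begin{corollary}\label{cor:fields}
Let $P\le S_k$ be transitive. Suppose that some coloring of $\{1,\ldots,k\}$ with at most $b$ colors is preserved only by the identity of $P$. Then $\alpha(P)\le3\lceil\log_3b\rceil$. In particular, $\alpha(P)\le3\lceil\log_3k\rceil$.
\end{corollary}

\begin{proof}
We may assume that $k\ge2$. Put $r=\lceil\log_3b\rceil$ and $M=(\bZ^k)^{\oplus r}$. Using elements of $\bF_3^r$ as colors, we obtain a regular orbit of $P$ on $M/3M$. By Lemma \ref{lem:minima} applied to $\bZ^k$, each surjection counted by $N(X;P,\bQ^k)$ has $\lambda_M(\varphi)\ll_kX^{1/k}$. Apply Proposition \ref{prop:lifts} with $G_0=G=P$ and $m=rk$.
\end{proof}

Our other regular orbits come from the usual count of fixed points, as in work on base sizes \cite{GM98, LS99}.

\begin{lemma}\label{lem:base}
Let $M$ be a faithful $G$-lattice, $V=M\otimes\bQ$ and $Q\ge1$. Suppose that for each $j\ge1$ at most $Q^j$ elements $g\in G$ have $\rk_V(g)=j$. If $3^{r/2}\ge3Q$, then $G$ has a regular orbit on $(M/3M)^r$.
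\end{lemma}

\begin{proof}
Let $g$ have prime order $p$, and put $j=\rk_V(g)$. The kernel of $1+g+\cdots+g^{p-1}$ is a saturated sublattice of $M$ of rank $j$, on which $g-1$ has determinant $\pm p^{j/(p-1)}$. This determinant has $3$-adic valuation at most $j/2$, so $g-1$ has rank at least $j/2$ on $M/3M$. The proportion of points of $(M/3M)^r$ fixed by some element of prime order is therefore at most $\sum_{j\ge1}Q^j3^{-rj/2}\le1/2$.
\end{proof}

\section{The general upper bound}\label{sec:general}

In this section, implied constants without subscripts are absolute. We use the following results on characters.

\begin{enumerate}
\item[(R)] Let $\chi^\mu$ be the character of $S_m$ attached to a partition $\mu$ of $m\ge10$, and let $\mu'$ be the conjugate partition. If $x\in S_m$ moves $s$ points, then $|\chi^\mu(x)|/\chi^\mu(1)\le\max(\mu_1/m,\mu_1'/m,q)^{bs}$, for absolute constants $0<q<1$ and $b>0$ (Roichman \cite{Roi96}). With $k:=m-\max(\mu_1,\mu_1')$ and $c_1:=b(1-q)$, this gives
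$$
|\chi^\mu(x)|/\chi^\mu(1)\le\exp(-c_1sk/m).
$$
\item[(G)] For all but finitely many quasisimple groups $L$ with $L/Z(L)$ of Lie type, we have $|\theta(x)|\le\frac{19}{20}\theta(1)$ for every nontrivial irreducible character $\theta$ and every noncentral $x\in L$ (Gluck \cite{Glu95}).
\item[(D)] Let $\theta$ be a faithful irreducible character of a quasisimple group $L$. If $L/Z(L)$ is of Lie type, then $\log|L|\ll(\log\theta(1))^2$ (Landazuri--Seitz \cite{LS74}). If $L/Z(L)\cong A_m$ with $m\ge10$, then $\theta(1)\ge m-1$; moreover $\theta(1)\gg m^2$ unless $L\cong A_m$ and $\theta$ is the restriction of $\chi^{(m-1,1)}$ (Rasala \cite{Ras77}, and Schur \cite{Sch11} for the double cover).
\end{enumerate}

\subsection{Primitive rational groups}

Let $W$ be a rational vector space of dimension $d$. Throughout this subsection, $\Gamma\le\GL(W)$ is finite and \emph{primitive over $\bQ$}. This means that $W$ is irreducible and is not induced from a rational representation of a proper subgroup. Put $\delta(g):=\rk_W(g)/d$ and $[g,h]:=g^{-1}h^{-1}gh$. The function $\delta$ is invariant under conjugation and inversion, and
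\begin{equation}\label{eq:delta}
\delta(gh)\le\delta(g)+\delta(h),\qquad\delta([g,h])\le2\delta(g),\qquad\tr(g)/d\ge1-2\delta(g).
\end{equation}

Let $R$ be a normal subgroup of $\Gamma$. By Clifford's theorem and primitivity, $W|_R$ is isotypic over $\bQ$. Its complex constituents are thus the Galois conjugates of one faithful irreducible character. If $R$ is abelian, it spans a subfield of $\End(W)$, so
\begin{equation}\label{eq:abelian}
R\text{ is cyclic},\qquad\phi(|R|)\le d,\qquad\delta(h)=1\text{ for all }1\ne h\in R,
\end{equation}
where $\phi$ is Euler's function.

Let $F$ be the Fitting subgroup of $\Gamma$, and let $E$ be the product of the components (the quasisimple subnormal subgroups). Distinct components commute with each other and with $F$, and $Z:=C_\Gamma(FE)$ is contained in $Z(F)$ \cite[Section 31]{Asc00}.

By \eqref{eq:abelian}, the characteristic abelian subgroups of each Sylow subgroup of $F$ are cyclic. By P.~Hall's theorem \cite[Theorem 5.4.9]{Gor80}, such a Sylow subgroup is a central product of an extraspecial or trivial group with a cyclic, dihedral, semidihedral or generalized quaternion group. Hence $[F,F]$ is abelian, and \eqref{eq:abelian} applies to it. Its centralizer $F_0$ in $F$ therefore has index at most $d$. The group $F_0$ has class at most $2$ and a faithful irreducible character of degree at most $d$, so $[F_0:Z(F_0)]\le d^2$ by \cite[Theorem 2.31]{Isa76}. Also $|Z(F_0)|\le2\phi(|Z(F_0)|)^2\le2d^2$. Thus
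\begin{equation}\label{eq:fitting}
|F|\le2d^5.
\end{equation}

An irreducible complex constituent of $W|_E$ is a tensor product of faithful irreducible representations of the components $L$. Call their characters $\theta_L$. The complex constituents of $W|_L$ are Galois conjugates of $\theta_L$, so for $h\in L$ the number $\delta(h)$ is the proportion of eigenvalues different from $1$ in the representation affording $\theta_L$. In particular,
\begin{equation}\label{eq:comp}
\theta_L(1)\ge2,\qquad\prod_L\theta_L(1)\le d,\qquad\operatorname{Re}\theta_L(h)/\theta_L(1)\ge1-2\delta(h)\quad(h\in L).
\end{equation}
We call $L$ \emph{symmetric} if $L\cong A_m$ with $m\ge10$ and $\theta_L$ extends to $S_m$.

\begin{lemma}\label{lem:gap}
There is an absolute constant $c_2>0$ such that $\delta(h)\ge c_2$ whenever $h\ne1$ lies in $F$ or in a component that is not symmetric.
\end{lemma}

\begin{proof}
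Let $1\ne h\in F$. If $h\in Z(F)$, then $\delta(h)=1$. Otherwise some commutator $[h,y]\in[F,F]$ is nontrivial, and $1=\delta([h,y])\le2\delta(h)$.

Now let $h\ne1$ lie in a component $L$ that is not symmetric. If $h\in Z(L)$, then $\delta(h)=1$ because $\theta_L$ is faithful. Suppose that $h$ is not central. Since $\delta(h)\ge1/\theta_L(1)\ge1/|L|$, we may ignore finitely many groups $L$. By (G), \eqref{eq:comp} and the classification, we are left with $L/Z(L)\cong A_m$ and $m\ge10$. Choose $y\in L$ whose image is a $3$-cycle not commuting with the image of $h$, and put $h':=[h,y]$. The image of $h'$ is a nontrivial product of two $3$-cycles, so it moves at most six points. It suffices to show that $\delta(h')\gg1$.

If $L=2.A_m$, then $h'$ is a noncentral element of a natural quasisimple subgroup $2.A_8$. The central involution is then a product of at most $8!$ conjugates of $h'$, so $\delta(h')\ge1/8!$. If $L=A_m$, then $\theta_L$ is one of the two constituents of $\chi^\mu|_{A_m}$ for some $\mu=\mu'$ \cite[Theorem 2.5.7]{JK81}, and $\mu_1\le(m+1)/2$. The two constituents agree on $h'$, since $h'$ commutes with a transposition. By (R), $|\theta_L(h')|/\theta_L(1)\le e^{-c_1/2}$, and \eqref{eq:comp} finishes the proof.
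\end{proof}

Let $L_i\cong A_{m_i}$ ($1\le i\le t$) be the symmetric components, and put $A:=L_1\times\cdots\times L_t$; we allow $t=0$. Write $\theta_{L_i}$ as the restriction of $\chi^{\mu^{(i)}}$, where the first row of $\mu^{(i)}$ is at least as long as its first column. Put $k_i:=m_i-\mu^{(i)}_1\ge1$. Let $S$ be the tensor product of the corresponding rational Specht modules, a representation of $\prod_iS_{m_i}$. It is absolutely irreducible on $A$, and $W|_A$ is a multiple of it. Hence $W=S\otimes W'$, with $A$ acting trivially on $W'$.

The Specht module of $\mu^{(i)}$ contains a nonzero vector $v_i$ fixed by the Young subgroup of type $\mu^{(i)}$, and hence by the pointwise stabilizer of some set of $k_i$ points. Put $v:=v_1\otimes\cdots\otimes v_t\in S$. For $x=(x_i)\in\prod_iS_{m_i}$, where $x_i$ moves $s_i$ points, put
$$
u(x):=\sum_{i=1}^t\frac{s_ik_i}{m_i}.
$$
A random $A_{m_i}$-translate of a set of $k_i$ points meets the support of $x_i$ with probability at most $s_ik_i/m_i$. Therefore
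\begin{equation}\label{eq:moved}
\#\{a\in A:xav\ne av\}\le u(x)|A|.
\end{equation}

\begin{lemma}\label{lem:small}
Let $c_3:=\min(c_1/8,\,c_2/2,\,1/12)$. Every $g\in\Gamma$ with $\delta(g)<c_3$ acts on $S\otimes W'$ as $x\otimes1$, for some $x\in\prod_iS_{m_i}$ with $u(x)\le4\delta(g)/c_1$.
\end{lemma}

\begin{proof}
First, $g$ normalizes every component $L$. Otherwise $g^{-1}Lg$ commutes with $L$, so $[[g,a],b]=[a,b]$ for all $a,b\in L$. Then $\delta([a,b])\le4\delta(g)<1/3$, and $\operatorname{Re}\theta_L([a,b])/\theta_L(1)>1/3$. This is impossible, because by Schur's lemma the average of $\theta_L([a,b])/\theta_L(1)$ over $a,b\in L$ is $\theta_L(1)^{-2}\le1/4$.

Let $\Lambda$ be the group of elements of $\Gamma$ that normalize each $L_i$ and centralize $F$ and all the other components. It is normal in $\Gamma$ and contains $A$. Since $\delta([g,h])<c_2$ for all $h$, Lemma \ref{lem:gap} shows that $g\in\Lambda$. Conjugation defines $\pi:\Lambda\to\prod_i\Aut(L_i)=\prod_iS_{m_i}$. Its kernel is $Z$, which is central in $\Lambda$, and $[\Lambda,\Lambda]\le AZ$. By Schur's lemma, each $h\in\Lambda$ acts as $\pi(h)\otimes\eta(h)$, where $\eta:\Lambda\to\GL(W')$ is a representation trivial on $A$. The algebra $\End_\Lambda(W')=\End_\Lambda(W)$ is simple, so $\eta$ is isotypic over $\bQ$.

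We claim that $\eta(g)=\pm1$. Since $\tr(g)>d/2$, we have
\begin{equation}\label{eq:eta}
|\tr\eta(g)|>\tfrac12\dim W'.
\end{equation}
For $h\in\Lambda$, write $[\eta(g),\eta(h)]=\eta(z)$ with $z\in Z$. Suppose that $z\ne1$. By \eqref{eq:abelian}, every eigenvalue $\zeta$ of $\eta(z)$ differs from $1$. On the corresponding eigenspace, $\eta(g)$ is conjugate to $\zeta\eta(g)$ and so has trace $0$. This contradicts \eqref{eq:eta}. Thus $\eta(g)$ lies in the center of the simple algebra spanned by $\eta(\Lambda)$, and its characteristic polynomial is a power of a single cyclotomic polynomial $\Phi_e$. The roots of $\Phi_e$ have sum $0$ or $\pm1$, so \eqref{eq:eta} forces $\phi(e)=1$. This proves the claim.

Put $x=\pi(g)$. By (R) and the claim,
$$
e^{-c_1u(x)}\ge\frac{|\tr_S(x)|}{\dim S}=\frac{\tr(g)}{d}\ge1-2\delta(g)\ge e^{-4\delta(g)}.
$$
Hence $u(x)\le4\delta(g)/c_1<1/2$. Choose an inner product on $S$ invariant under $\prod_iS_{m_i}$. Schur's lemma and \eqref{eq:moved} give
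$$
\frac{\tr_S(x)}{\dim S}=\frac1{|A|}\sum_{a\in A}\frac{\langle xav,av\rangle}{\langle v,v\rangle}\ge1-2u(x)>0.
$$
As $\tr(g)>0$, we must have $\eta(g)=1$.
\end{proof}

\begin{proposition}\label{prop:prim}
There is an absolute constant $\kappa\ge2$ such that the following hold for every $\Gamma$ as above and every $\Gamma$-stable lattice $M_0$ of full rank in $W$.
\begin{enumerate}
\item[(a)] There is $0\ne w\in W$ such that each $g\in\Gamma$ moves at most $\kappa\delta(g)|\Gamma\cdot w|$ points of $\Gamma\cdot w$.
\item[(b)] The group $\Gamma$ has a regular orbit on $(M_0/3M_0)^r$ for some $1\le r\le\kappa\log2d$.
\item[(c)] There is a transitive $\Gamma$-set $\Sigma$ whose kernel has a regular orbit on $(M_0/3M_0)^r$ for some $1\le r\le\kappa$. Moreover, either $\Sigma$ is a point, or $m:=|\Sigma|$ satisfies $m\ge10$, $\sqrt d<m-1\le d$ and
\begin{equation}\label{eq:index}
\rk_\Sigma(g)\le\frac{m}{m-2}\rk_W(g)\quad\text{for all }g\in\Gamma.
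\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
For (a), take $w=v\otimes w'$ with $0\ne w'\in W'$. If $\delta(g)\ge c_3$, the assertion is trivial once $\kappa\ge1/c_3$. Otherwise, apply Lemma \ref{lem:small} and \eqref{eq:moved} to $\gamma^{-1}g\gamma$, where $\gamma\in\Gamma$. They show that $g$ moves $\gamma aw$ for at most a proportion $4\delta(g)/c_1$ of the elements $a\in A$. Averaging over $\gamma$ gives (a).

Call $L_i$ \emph{dominant} if $\mu^{(i)}=(m_i-1,1)$ and $m_i-1>\sqrt d$. By \eqref{eq:comp} there is at most one dominant component, so it is normal in $\Gamma$. If there is one, say $A_m$, let $\Gamma$ act on $\Sigma=\{1,\ldots,m\}$ through $\Aut(A_m)=S_m$. Otherwise let $\Sigma$ be a point. Let $\Gamma_0$ be the kernel of the action on $\Sigma$. By Lemma \ref{lem:base}, the regular orbits in (b) and (c) exist provided that, for all $j\ge1$,
\begin{equation}\label{eq:count}
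\#\{g\in\Gamma:\rk_W(g)=j\}\le(2d)^{O(j)}\quad\text{and}\quad\#\{g\in\Gamma_0:\rk_W(g)=j\}\le e^{O(j)}.
\end{equation}

Let $L$ be a component that is not dominant. By (D), if $L/Z(L)\cong A_{m'}$ then $m'\ll\sqrt d$, and in all cases $\log|L|\ll\sqrt d\log2d$. Also $|\Aut(L)|\le|L|^2$, since quasisimple groups are generated by two elements. There are at most $\log_2d$ such components. The group $\Gamma_0/Z$ acts faithfully on their product with $F$, and $|\Aut(F)|\le|F|^{\log_2|F|}$. Using \eqref{eq:fitting} and $[\Gamma:\Gamma_0]\le(d+1)!$, we find that
$$
\log|\Gamma_0|\ll\sqrt d(\log2d)^2\ll d\quad\text{and}\quad\log|\Gamma|\ll d\log2d.
$$
This proves \eqref{eq:count} for $j\ge c_3d$.

If $\rk_W(g)=j<c_3d$, then $g=x\otimes1$ with $\sum_is_i/m_i\ll j/d$, by Lemma \ref{lem:small}. View $x$ as a permutation of $\sum_im_i$ points, which moves $s=\sum_is_i$ of them. By (D) and \eqref{eq:comp}, $\sum_im_i\le2d$, so $s\ll j$. If $g\in\Gamma_0$, then $s_i\ne0$ only when $m_i\ll\sqrt d$, so $s\ll j/\sqrt d$. At most $(2d)^{2s}$ permutations of $2d$ points move at most $s$ points. This proves \eqref{eq:count} in the remaining range.

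It remains to prove \eqref{eq:index} when there is a dominant component $A_m$. Write $W=S_0\otimes W''$, where $S_0$ is the standard representation of $S_m$. By Schur's lemma, $g\in\Gamma$ acts as $x\otimes y$, where $x$ is its image in $S_m$. Let $\zeta$ be an eigenvalue of $y$, and let $f$ be the multiplicity of $\zeta^{-1}$ as an eigenvalue of $x$ on $S_0$. Then $\rk_W(g)\ge m-1-f$. If $\zeta=1$, the right-hand side equals $\rk_\Sigma(g)$. If $\zeta\ne1$, then $f$ is at most the number of cycles of $x$ of length at least $2$. In that case $\rk_W(g)\ge\rk_\Sigma(g)-1$ and $\rk_W(g)\ge(m-2)/2$, which together give \eqref{eq:index}.
\end{proof}

\subsection{Proofs of the main results}

Let $V$ be an irreducible rational representation of dimension $n$ of a finite group $G$. Write $V=\Ind_{G_1}^GW$, where $W$ is a rational representation of a subgroup $G_1$ and $d=\dim W$ is minimal. The image $\Gamma$ of $G_1$ in $\GL(W)$ is then primitive over $\bQ$, and $[G:G_1]=n/d$.

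Let $g\in G$. For each cycle $c$ of $g$ on $G/G_1$, let $l_c$ be its length, choose a coset $xG_1$ in it, and let $h_c\in\Gamma$ be the image of $x^{-1}g^{l_c}x\in G_1$. For every rational representation $U$ of $\Gamma$, the fixed space of $g$ on $\Ind_{G_1}^GU$ is isomorphic to $\bigoplus_cU^{h_c}$. Hence
\begin{equation}\label{eq:ind}
\rk_{\Ind U}(g)=\sum_c\bigl((l_c-1)\dim U+\rk_U(h_c)\bigr).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:orbit}]
Take the vector $w\in W\subset V$ of Proposition \ref{prop:prim}(a). Its $G$-orbit is the disjoint union of the $n/d$ sets $x(\Gamma\cdot w)$, for $xG_1\in G/G_1$. If $l_c=1$, then $g$ acts on the corresponding set as $h_c$ acts on $\Gamma\cdot w$. If $l_c\ge2$, then $l_c\le\kappa(l_c-1)$. By \eqref{eq:ind}, the proportion of $G\cdot w$ moved by $g$ is at most
\begin{equation*}
\frac dn\sum_c\kappa\bigl(l_c-1+\delta(h_c)\bigr)=\kappa\,\frac{\rk_V(g)}n.\qedhere
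\end{equation*}
\end{proof}

The other three theorems follow from one comparison.

\begin{proposition}\label{prop:reduction}
Let $V$ be a faithful rational representation of dimension $n$ of a finite group $G$. Let $\alpha$ be the maximum of $\alpha(P)$ over the transitive permutation groups $P$ of degree at most $2n$ that are quotients of $G$. Then $\beta(G,V)\le\alpha+C_0$, where $C_0$ is absolute.
\end{proposition}

\begin{proof}
Suppose first that $V$ is irreducible, and keep the notation above. Choose a $\Gamma$-stable lattice $M_0$ of full rank in $W$, and put $M:=\bigoplus_xxM_0\subset V$, where $x$ runs over representatives of $G/G_1$. Scale the vector $v$ of Theorem \ref{thm:orbit} so that it lies in $M$. The rank of a permutation is at most the number of points it moves, so $\rk_{G\cdot v}(g)\le\kappa|G\cdot v|\rk_V(g)/n$. By Lemmas \ref{lem:cond} and \ref{lem:minima}, every surjection $\varphi:G_{\bQ}\twoheadrightarrow G$ satisfies
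\begin{equation}\label{eq:lambda}
\lambda_M(\varphi)\ll_{G,M}C_V(\varphi)^{\kappa/n}.
\end{equation}

Let $\Sigma$ be either a point or the set of Proposition \ref{prop:prim}(c). Suppose that $u\in(M_0/3M_0)^r$ has trivial stabilizer in the kernel $\Gamma_0$ of the action on $\Sigma$. The induced $G$-set $\Omega:=G\times_{G_1}\Sigma$ is transitive and has $|\Sigma|n/d\le2n$ elements. Let $G_0$ be its kernel, and put $P:=G/G_0$. Comparing \eqref{eq:ind} for $U=\bQ[\Sigma]$ and $U=W$ term by term, we obtain $\rk_\Omega\le t\rk_V$, where
$$
t=\frac1d\ \text{ if }|\Sigma|=1,\qquad t=\frac m{m-2}\ \text{ if }|\Sigma|=m\ge10.
$$
Here the second case uses \eqref{eq:index} and $d\ge m-1$.

The point $\sum_xxu\in(M/3M)^r$ has trivial stabilizer in $G_0$. Indeed, if $g\in G_0$ fixes it, then each $x^{-1}gx$ lies in $G_1$, maps into $\Gamma_0$ and fixes $u$. Thus $g$ acts trivially on each $xW$, and $g=1$.

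Now let $\varphi$ be counted by $N(X;G,V)$. By Lemma \ref{lem:cond}, the induced surjection $\psi:G_{\bQ}\twoheadrightarrow P$ has $C_\Omega(\psi)\ll_{G,V}X^t$, so there are $O_{G,V,\varepsilon}(X^{t\alpha+\varepsilon})$ possibilities for $\psi$. By \eqref{eq:lambda} and Proposition \ref{prop:lifts}, applied to the lattice $M^{\oplus r}$ of rank $rn$, each $\psi$ arises from $O_{G,V,\varepsilon}(X^{(3+\varepsilon)\kappa r})$ surjections $\varphi$. Therefore
\begin{equation}\label{eq:beta}
\beta(G,V)\le t\alpha+3\kappa r.
\end{equation}

If the set in Proposition \ref{prop:prim}(c) is a point, then \eqref{eq:beta} gives $\beta(G,V)\le\alpha+3\kappa^2$. Suppose that it has $m\ge10$ elements. If $m\ge\alpha$, then \eqref{eq:beta} gives
$$
\beta(G,V)\le\alpha+\frac{2\alpha}{m-2}+3\kappa^2\le\alpha+3+3\kappa^2.
$$
If $m<\alpha$, then $9\le d<\alpha^2$. In this case we take $\Sigma$ to be a point and use Proposition \ref{prop:prim}(b), which gives
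$$
\beta(G,V)\le\frac\alpha9+3\kappa^2\log(2\alpha^2)\le\alpha+O(1).
$$
This proves the irreducible case, with an absolute constant $C_0$.

In general, write $V=\bigoplus_iV_i$ with $V_i$ irreducible, and let $H_i$ be the image of $G$ in $\GL(V_i)$. Every quotient of $H_i$ is a quotient of $G$, so $\beta(H_i,V_i)\le\alpha+C_0$. As in \cite[Section 3]{Lee26b}, a surjection $\varphi$ is determined by the induced surjections $\varphi_i:G_{\bQ}\twoheadrightarrow H_i$, and $C_V(\varphi)=\prod_iC_{V_i}(\varphi_i)$. For $b>\alpha+C_0$, it follows that
$$
N(X;G,V)\le X^b\prod_i\sum_{\varphi_i}C_{V_i}(\varphi_i)^{-b}\ll_{G,V,b}X^b,
$$
since each of the series converges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comp}]
The upper bound follows from \eqref{eq:sum}, \eqref{eq:tori} and Proposition \ref{prop:reduction}. For the lower bound, let $K$ be a field of degree $k\le n$. The torus $R_{K/\bQ}\G_m\times\G_m^{n-k}$ has conductor $D_K$. Its splitting field is the normal closure of $K$, so at most $O_n(1)$ fields give the same torus. Thus $N_k(X)\ll_nN_n^{\tor}(X)$.
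\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alt}]
Let $P\le S_k$ be a transitive quotient of $H$, with $k\ge2$. It has no composition factor $A_m$ with $m>a$, so $|P|\le a!^{(k-1)/(a-1)}\le a^k$ by Mar\'oti \cite[Corollary 1.5]{Mar02}. By Duyan--Halasi--Mar\'oti \cite[Theorem 1.2]{DHM18}, there is a coloring with at most $48|P|^{1/k}\le48a$ colors preserved only by the identity of $P$. Corollary \ref{cor:fields} gives $\alpha(P)\le3\log_3a+15$. Now apply Proposition \ref{prop:reduction} and \eqref{eq:tori}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Corollary \ref{cor:fields}, every transitive group $P$ of degree at most $2n$ has $\alpha(P)\le3\log_3n+5$. By Proposition \ref{prop:reduction} and \eqref{eq:tori},
$$
N_n^{\tor}(X;H)\ll_HX^{3\log_3n+C_0+6}
$$
for every finite $H\le\GL_n(\bZ)$. Summing over $H$ in \eqref{eq:sum} gives the theorem.
\end{proof}

\end{document}
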